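\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\newtheorem{scase}{Case}
\theoremstyle{plain}
\newcommand{\thmtitle}{}
\newtheorem*{innernamed}{\thmtitle}
\newenvironment{namedtheorem}[1]
 {\renewcommand{\thmtitle}{#1}\begin{innernamed}}{\end{innernamed}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\Z}{\mathbb Z}

\title{Periodic groups with locally finite\\ centralizers of involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Shunkov, a periodic group is locally finite as soon as one of its involutions has a finite centralizer. Problem 15.101 of the Kourovka Notebook asks whether it suffices that the centralizer be locally finite with finite Sylow 2-subgroups. We show that it does not. We construct a 2-generator infinite simple periodic group, with Sylow 2-subgroups of order two, in which every proper subgroup is locally finite. This group is sharply 2-transitive of characteristic 2, so periodic sharply 2-transitive groups of that characteristic need not split. The main tool is an action on a tree which computes the centralizers of involutions in a Dehn filling of a hyperbolic group.
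\end{abstract}

Two involutions in a periodic group generate a finite subgroup. One therefore expects a periodic group to be governed, like a finite group, by the centralizers of its involutions. The basic result of this kind is Shunkov's theorem, recalled below, which treats finite centralizers. Problem 15.101 of the Kourovka Notebook \cite{Kour} asks whether a periodic group is locally finite when the centralizer of some involution is locally finite and has finite Sylow 2-subgroups. There are positive results for special infinite centralizers, such as \cite{So16}. On the other hand, Sozutov and Durakov showed that the $Z^*$-theorem fails for periodic groups \cite{SD13}.

A parallel question concerns sharply 2-transitive groups. Such a group {\em splits} if it has a nontrivial abelian normal subgroup. It has {\em characteristic 2} if its involutions fix no point. Otherwise its characteristic is the order of a product of two distinct involutions, or 0 if that order is infinite. Rips, Segev and Tent found the first non-split examples, in characteristic 2 \cite{RST}, and Amelio, Andr\'e and Tent reached large odd characteristics \cite{AAT}. All these groups have elements of infinite order. The closest work to ours is that of Amelio \cite{Am25}, who obtained periodic examples in large odd characteristics. His groups are not finitely generated. Their finite subgroups have bounded order, so the centralizers of their involutions are not locally finite. We know of no earlier periodic non-split example in characteristic 2.

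One group settles both questions.

\begin{namedtheorem}{Theorem}
There is a 2-generator infinite simple periodic group, with Sylow 2-subgroups of order two, all of whose proper subgroups are locally finite. It is sharply 2-transitive of characteristic 2.
\end{namedtheorem}

It costs nothing to prescribe part of the local structure, so we prove a more precise form. A subgroup $H\le G$ is {\em malnormal} if $H\cap H^g=1$ for all $g\in G\setminus H$.

\begin{namedtheorem}{Monster Theorem}
Let $p$ be an odd prime, $C_0$ a finite group with exactly one involution $t$, and $H_0$ a nontrivial finite group of odd order. Every non-elementary torsion-free hyperbolic group $\Lambda$ has an infinite simple periodic quotient $G$, containing $C_0$ and $H_0$, with the following properties.
\begin{enumerate}
\item Every proper subgroup of $G$ is locally finite.
\item The centralizer $C=C_G(t)$ is malnormal, and $C=P\rtimes C_0$ for a $p$-group $P$. Every 2-subgroup of $G$ is conjugate into $C_0$.
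\item $G$ is sharply 2-transitive of characteristic 2, with point stabilizer $H=Q\rtimes H_0$ for a $p$-group $Q$.
\item $G=HC$, and $G=\gen{t,h}$ for every nontrivial $h\in H$.
\end{enumerate}
\end{namedtheorem}

The first theorem is the case $C_0=\gen t$. The Sylow 2-subgroups may be any nontrivial cyclic or generalized quaternion 2-group, and a suitable $\Lambda$ gives $G$ property (T). By (i) and (iii), Mazurov's question whether a sharply 2-transitive group with locally finite point stabilizers splits \cite[12.48(a)]{Kour} has a negative answer even for periodic groups. If $H_0$ is a $p$-group then so is $H$. In contrast, Suchkov proved that a sharply 2-transitive group whose point stabilizer is a 2-group is finite \cite{Su01}.

The two questions now stand as follows.

\begin{namedtheorem}{Status}
A periodic group is locally finite if some involution has a finite centralizer, but need not be so if every involution has centralizer $\Z/2\Z\times P$ with $P$ a locally finite $p$-group. Non-split periodic sharply 2-transitive groups exist in characteristic 2, and in every large prime characteristic congruent to 3 modulo 4.
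\end{namedtheorem}

This combines the Monster Theorem with two earlier results.

\begin{namedtheorem}{Shunkov's Theorem}[\cite{Sh72}]
A periodic group containing an involution with finite centralizer is locally finite.
\end{namedtheorem}

\begin{namedtheorem}{Bounded Exponent Theorem}[\cite{Am25}]
For every sufficiently large prime $q\equiv3\pmod4$ there is a non-split sharply 2-transitive group of characteristic $q$ and finite exponent.
\end{namedtheorem}

We obtain $G$ as a limit of hyperbolic groups, following Ol'shanskii \cite{Ol93}, and we gain transitivity by the free extensions of \cite{RST,TZ}. The difficulty is that killing a power of a product of two involutions makes the centralizer of an involution infinite. We compute the new centralizer exactly, find that it is virtually free and malnormal, and then make it finite again by a second Dehn filling. This gives no control over the derived length of $C$. In particular, we do not settle the case of a quasicyclic centralizer \cite[15.54]{Kour}.

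\section{Fillings and centralizers}

This section describes how normalizers of subgroups of prime order change under a Dehn filling. Throughout, hyperbolic means word hyperbolic, and a group is {\em elementary} if it is virtually cyclic, possibly finite. We use Bass--Serre theory \cite{Serre} freely.

\subsection{Quotients of hyperbolic groups}

\begin{definition}
A family $\cP$ of subgroups of $G$ is {\em malnormal} if no nontrivial element fixes two points of the $G$-set $\bigsqcup_{P\in\cP}G/P$. It is {\em almost malnormal} if no infinite subgroup does so.
\end{definition}

\begin{fact}[{\cite[III.$\Gamma$]{BH}; \cite{Ol93,MS,KM}}]\label{hyp}
Let $G$ be a hyperbolic group.
\begin{enumerate}
\item Centralizers of elements are quasiconvex, as are finitely generated undistorted subgroups.
\item An element $x$ of infinite order lies in a unique maximal elementary subgroup $E(x)$. This subgroup contains $C_G(x)$, and is quasiconvex and almost malnormal.
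\item $G$ has finitely many conjugacy classes of finite subgroups. It acts on a finite-dimensional simplicial complex $X$ so that the stabilizer of each simplex is finite and fixes it pointwise, and $X^A$ is contractible for every finite $A\le G$.
\item Free products of two hyperbolic groups, and HNN extensions of $G$ over finite subgroups, are hyperbolic.
\end{enumerate}
\end{fact}

We use two kinds of quotient. The first forces a given subgroup to generate.

\begin{fact}[{\cite[Theorems 1 and 2]{Ol93}; \cite[Lemma 1.1 and Theorem 1]{Mi05}}]\label{olsh}
Let $K$ be a non-elementary subgroup of a hyperbolic group $G$, normalizing no nontrivial finite subgroup. Let $S\subseteq G$ be finite. Then there is an epimorphism $\pi$ from $G$ onto a hyperbolic group $\bar G$ such that
\begin{enumerate}
\item $\pi(K)=\bar G$, and $\ker\pi$ is torsion-free;
\item $\pi$ induces a bijection between the conjugacy classes of elements of finite order in $G$ and in $\bar G$;
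\item $C_{\bar G}(\pi(a))=\pi(C_G(a))$ for all $a\in S$.
\end{enumerate}
\end{fact}

The second is Dehn filling. A hyperbolic group is hyperbolic relative to any finite almost malnormal family of quasiconvex subgroups \cite[Theorem 7.11]{Bow}, so the filling theorems apply to such families.

\begin{fact}[{\cite[Theorem 1.1 and Corollary 1.2]{Os07}; \cite[Theorem 4.8]{GMS}; \cite{Sun}}]\label{fill}
Let $\cP$ be a finite almost malnormal family of quasiconvex subgroups of a hyperbolic group $G$. There is a finite set $\Phi\subseteq G\setminus\{1\}$ with the following property. For each $P\in\cP$ let $M_P$ be a torsion-free normal subgroup of finite index in $P$, disjoint from $\Phi$. Let $M$ be the normal closure in $G$ of these subgroups. Then
\begin{enumerate}
\item $M\cap P=M_P$ for each $P\in\cP$;
\item $\bar G=G/M$ is hyperbolic;
\item $M$ is the free product of the groups $gM_Pg^{-1}$, where $P$ runs over $\cP$ and $g$ over a suitable set of representatives for $G/MP$.
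\end{enumerate}
\end{fact}

We call such a quotient a {\em deep filling} of $\cP$, and denote images in it by bars. Part (iii) is the Cohen--Lyndon property. It shows that $M$ is torsion-free, so finite subgroups of $G$ embed in $\bar G$. A finite member $P$ of $\cP$ has $M_P=1$. It may be omitted when the cited theorems are applied, since (i) holds for it automatically.

\subsection{The tree of lifts}

Fix a deep filling $\bar G=G/M$ of $\cP$, and put
\[ \cC=\bigsqcup_{P\in\cP}G/P,\qquad
\bar\cC=M\backslash\cC=\bigsqcup_{P\in\cP}\bar G/\bar P. \]

\begin{definition}
Let $\bar A\le\bar G$ have prime order $\ell$. A {\em lift} of $\bar A$ is a subgroup of order $\ell$ in $G$ with image $\bar A$. We define a bipartite graph $T(\bar A)$.
\begin{itemize}
\item The vertices of the {\em first kind} are the $M$-conjugacy classes $[A]$ of lifts.
\item The vertices of the {\em second kind} are the points of $\bar\cC$ fixed by $\bar A$.
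\item The edges are the $M$-orbits $[A,c]$ of pairs consisting of a lift $A$ and a point $c\in\cC$ fixed by $A$. The edge $[A,c]$ joins $[A]$ to $Mc$.
\end{itemize}
\end{definition}

The group $N_{\bar G}(\bar A)$ acts on $T(\bar A)$. The stabilizer of $[A]$ is the image of $N_G(A)$. The stabilizer of $[A,c]$ is the image of $N_G(A)\cap G_c$.

\begin{lemma}\label{tree}
The graph $T(\bar A)$ is a nonempty tree.
\end{lemma}

The proof combines the Cohen--Lyndon property with Smith theory. Spaces of the kind we use were built from that property by Petrosyan and Sun \cite{PS}. Locating torsion by homological means goes back to Serre and Huebschmann \cite{Hu79}.

\begin{fact}[{\cite[VII.10.5]{Brown}}]\label{smith}
Let a group of prime order $\ell$ act on a finite-dimensional CW-complex, permuting the cells and fixing each invariant cell pointwise. If the complex is $\mathbb F_\ell$-acyclic, then the fixed point set is nonempty and $\mathbb F_\ell$-acyclic.
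\end{fact}

\begin{proof}[Proof of Lemma \ref{tree}]
Take $X$ as in Fact \ref{hyp}(iii), and let $Y$ be the join of $X$ with the discrete set $\cC$. Thus $Y$ is $X$ with one cone attached for each $c\in\cC$. The group $\bar G$ acts on the finite-dimensional complex $Y/M$, and the stabilizer of each cell fixes it pointwise.

We claim that $Y/M$ is acyclic. The torsion-free group $M$ acts freely on the contractible complex $X$. We obtain $Y/M$ from $X/M$ by attaching, for one point $c$ in each $M$-orbit on $\cC$, the cone on $X/M_c$ along the covering map $X/M_c\to X/M$. Here $M_c$ is the stabilizer of $c$ in $M$. By Fact \ref{fill}(i) and (iii), the points $c$ can be chosen so that $M$ is the free product of the groups $M_c$. Hence
\[ \bigoplus_c\tilde H_*(X/M_c)\longrightarrow\tilde H_*(X/M) \]
is an isomorphism. The exact sequence of the pair $(Y/M,X/M)$ now proves the claim. By Fact \ref{smith}, the set $Z=(Y/M)^{\bar A}$ is nonempty and connected, and $H_1(Z;\mathbb F_\ell)=0$.

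The cone points in $Z$ are the vertices of the second kind. A point $y\in Y\setminus\cC$ has a finite stabilizer in $G$, which maps isomorphically onto the stabilizer of $My$ in $\bar G$. So $My\in Z$ if and only if $y$ is fixed by a lift $A$, and then $A$ is determined by $y$. Also $Y^A$ is the join of $X^A$ and $\cC^A$. It follows that $Z$ is the disjoint union of its cone points, one copy of $X^A/N_M(A)$ for each vertex $[A]$, and one open cylinder
\[ \bigl(X^A/N_{M_c}(A)\bigr)\times(0,1) \]
for each edge $[A,c]$. This cylinder runs from $X^A/N_M(A)$ to the cone point $Mc$.

Thus $Z$ is a graph of nonempty connected spaces with underlying graph $T(\bar A)$. So $T(\bar A)$ is nonempty and connected, and $\pi_1(Z)$ maps onto the free group $\pi_1(T(\bar A))$. Since $H_1(Z;\mathbb F_\ell)=0$, that free group is trivial.
\end{proof}

\begin{corollary}\label{star}
Suppose that each lift of $\bar A$ fixes at most one point of $\cC$. Then one of the following holds.
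\begin{enumerate}
\item $\bar A$ fixes no point of $\bar\cC$, and $N_{\bar G}(\bar A)$ is the image of $N_G(A)$ for a lift $A$.
\item $\bar A$ fixes exactly one point of $\bar\cC$, and so $N_{\bar G}(\bar A)$ lies in the finite stabilizer of that point.
\end{enumerate}
\end{corollary}

\begin{proof}
Vertices of the first kind have degree at most one. Since $T(\bar A)$ is connected, it has at most one vertex of the second kind. If it has none, it consists of a single vertex $[A]$.
\end{proof}

\subsection{Malnormal centralizers}

The next lemma will keep our groups infinite.

\begin{lemma}\label{count}
Let $G$ be a group whose involutions are all conjugate to the involution $t$, and let $H$ be a subgroup without involutions. Suppose that $C=C_G(t)$ and $H$ are malnormal. Then $t$ is the only involution of $C$, and the family $\{C,H\}$ is malnormal. Any subgroup $K$ with $t\in K$ and $K\cap H\ne1$ is infinite.
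\end{lemma}

\begin{proof}
If $t^g\in C$ then $t^g\in C\cap C^g$, so $g\in C$ and $t^g=t$. If $1\ne x\in C\cap H^g$, then $t$ centralizes $x$, so $t\in H^g$ by malnormality. This is impossible, so $\{C,H\}$ is malnormal.

Suppose that $K$ is finite. For a nontrivial malnormal subgroup $B$ of $K$, the conjugates of $B$ contain $|K:B|(|B|-1)\ge|K|/2$ nontrivial elements. For $B=K\cap C$ and $B=K\cap H$ these two sets are disjoint. This gives at least $|K|$ nontrivial elements, which is absurd.
\end{proof}

For a finite group $B$ with unique involution $t$, write
\[ B^+=\gen{B,\,s\mid s^{-1}ts=t} \]
for the HNN extension over $\gen t$. Our operations will enlarge the centralizer of $t$ in exactly this way.

\begin{lemma}\label{crit}
Let $G$ be a hyperbolic group in which elements of odd prime order have finite centralizers. Let $B\le G$ be finite with unique involution $t$, and put $C=C_G(t)$. Suppose that $C=B$ or $C=B^+$, and that $C_G(x)\le B$ for each $x\in B$ of odd prime order. Then $C$ is malnormal, and $C=F\rtimes B$ with $F$ free of finite rank.
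\end{lemma}

\begin{proof}
The kernel of the retraction $B^+\to B$ killing $s$ has finite index and acts freely on the Bass--Serre tree. This gives $F$. Finite subgroups of $C$ are conjugate in $C$ into $B$. Hence $t$ is the only involution of $C$, and $C_G(x)\le C$ for every $x\in C$ of odd prime order.

Suppose that $1\ne x\in C\cap C^g$ with $t^g\ne t$. We may assume that $x$ has prime or infinite order. If $x$ is an involution, then $t=x=t^g$. If $x$ has odd prime order, then $t^g\in C_G(x)\le C$, so again $t^g=t$. Therefore $x$ has infinite order.

By Fact \ref{hyp}(ii), the center of $C_G(x)$ has finite index. So the dihedral subgroup $\gen{t,t^g}$ of $C_G(x)$ is finite. If $tt^g$ had even order, then $\gen{tt^g}$ would contain an involution of $C$ other than $t$. Thus some power of $tt^g$ has odd prime order. This power centralizes $x$, a contradiction.
\end{proof}

\section{Proof of the Monster Theorem}

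Fix $p$, $C_0$, $H_0$ and $\Lambda$ as in the theorem. We first describe the finite stages of the construction and three operations on them, and then pass to the limit.

\subsection{Admissible triples}

\begin{definition}
Let $G$ be a hyperbolic group with an involution $t$ and a subgroup $H$, and put $C=C_G(t)$. The triple $(G,t,H)$ is {\em admissible} if
\begin{enumerate}
\item every involution of $G$ is conjugate to $t$;
\item every element of odd prime order has a finite centralizer;
\item $C$ and $H$ are malnormal, and $H$ is nontrivial, quasiconvex and without involutions.
\end{enumerate}
It is {\em closed} if in addition $C$ and $H$ are finite.
\end{definition}

\begin{definition}
A {\em move} from a closed triple $(G,t,H)$ to a closed triple $(G',t',H')$ is a homomorphism $\pi:G\to G'$ with $\pi(t)=t'$, injective on $C$ and on $H$, such that
\[ C_{G'}(t')=P\rtimes\pi(C)\quad\text{and}\quad H'=Q\rtimes\pi(H) \]
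for some finite $p$-groups $P$ and $Q$, possibly trivial.
\end{definition}

A composite of moves is a move. The following lemma restores closedness after an operation has made $C$ or $H$ infinite.

\begin{lemma}\label{close}
Let $(G,t,H)$ be admissible. Suppose that $C=F\rtimes B$ and $H=F'\rtimes B'$, where $F$ and $F'$ are free of finite rank, $B$ and $B'$ are finite, $t\in B$ and $B'\ne1$. Then $G$ has a quotient $\bar G$, in which $B$ and $B'$ embed, such that $(\bar G,\bar t,\bar H)$ is closed and
\[ C_{\bar G}(\bar t)=P\rtimes\bar B,\qquad \bar H=Q\rtimes\bar B' \]
for finite $p$-groups $P$ and $Q$.
\end{lemma}

\begin{proof}
The family $\{C,H\}$ is malnormal by Lemma \ref{count}, and its members are quasiconvex. Free groups are residually finite $p$-groups. So there is a deep filling in which $M_C$ and $M_H$ are characteristic subgroups of $p$-power index in $F$ and $F'$. Then $\bar C=P\rtimes\bar B$ and $\bar H=Q\rtimes\bar B'$, with $P=F/M_C$ and $Q=F'/M_H$. The group $\bar H$ has odd order. The central involution $\bar t$ is the only involution of $\bar C$, since $\bar B$ contains a Sylow 2-subgroup of $\bar C$.

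Corollary \ref{star} applies to every subgroup $\bar A$ of prime order. No such subgroup fixes two points of $\bar\cC$, so the finite subgroups $\bar C$ and $\bar H$ are malnormal. In particular $C_{\bar G}(\bar t)=\bar C$.

Every involution of $G$ fixes a point of $\cC$. So in alternative (i) of the corollary the lift $A$ has odd order, and $N_G(A)$ is finite. Thus $N_{\bar G}(\bar A)$ is finite in both alternatives. Each involution of $\bar G$ falls under alternative (ii), so it is conjugate into $\bar C$, and hence to $\bar t$.
\end{proof}

\subsection{Three moves}

In this subsection we work under the following assumption.

\begin{hypothesis}
The triple $(G,t,H)$ is closed.
\end{hypothesis}

Every nontrivial element of finite order then has a finite centralizer. Consequently
\begin{equation}\tag{$\star$}
\text{no infinite subgroup of $G$ normalizes a nontrivial finite subgroup.}
\end{equation}
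In particular, an infinite elementary subgroup is cyclic or dihedral, and has no nontrivial element of odd order. By Lemma \ref{count}, any subgroup containing $t$ and meeting $H$ nontrivially is therefore non-elementary.

\begin{lemma}\label{generate}
For every non-elementary subgroup $K\le G$ there is a move $\pi:G\to\bar G$ with $\pi(K)=\bar G$.
\end{lemma}

\begin{proof}
By $(\star)$ we may apply Fact \ref{olsh}. Let $S$ consist of $C$, $H$, and representatives of the classes of elements of finite order. Then $\pi$ is injective on finite subgroups, and the involutions of $\bar G$ are conjugate. Nontrivial elements of finite order in $\bar G$ have finite centralizers, and $C_{\bar G}(\pi(t))=\pi(C)$.

Let $B$ be $C$ or $H$. Suppose that $\pi(a)^y=\pi(b)$ for nontrivial $a,b\in B$ and some $y\in\bar G$. By Fact \ref{olsh}(ii) we have $a^k=b$ for some $k\in G$, and $k\in B$ by malnormality. Now
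\[ y\,\pi(k)^{-1}\in C_{\bar G}(\pi(a))=\pi(C_G(a))\le\pi(B). \]
So $\pi(B)$ is malnormal, and $(\bar G,\pi(t),\pi(H))$ is closed.
\end{proof}

\begin{lemma}\label{kill}
For every $x\in G$ of infinite order there is a surjective move under which the image of $x$ has finite order.
\end{lemma}

\begin{proof}
The group $E=E(x)$ is infinite cyclic or infinite dihedral. Let $\gen r$ be its largest infinite cyclic subgroup. The family $\cP=\{E,C,H\}$ is almost malnormal. Take a deep filling with $M_C=M_H=1$ and $M_E=\gen{r^n}$, where $n$ is a large power of $p$. Then $\bar E$ is cyclic of order $n$ or dihedral of order $2n$, and $\bar x$ has finite order. We examine the subgroups $\bar A\le\bar G$ of prime order.

\begin{scase}
$\bar A$ has odd order.
\end{scase}

No lift of $\bar A$ is conjugate into $E$, and $\{C,H\}$ is malnormal. So Corollary \ref{star} applies. It shows that $N_{\bar G}(\bar A)$ is finite and that $\bar A$ fixes at most one point of $\bar\cC$. Hence $\bar H$, which has odd order, is malnormal. Also, each element of odd prime order in $\bar C$ has its centralizer inside $\bar C$.

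\begin{scase}
$\bar A$ has order two.
\end{scase}

The tree $T(\bar A)$ is nonempty. If it has a vertex of the second kind, then $\bar A$ is conjugate into $\bar C$ or $\bar E$, and the involutions of these groups are images of involutions. So $\bar A$ has a lift in any event. Thus all involutions of $\bar G$ are conjugate, and we may take $\bar A=\gen{\bar t}$.

Let $C^*=C_{\bar G}(\bar t)$ act on $T(\bar A)$. An element of $G$ conjugating one lift of $\bar A$ to another has its image in $C^*$. So there is one orbit of vertices of the first kind, with stabilizer $\bar C$. For the same reason, the orbits of edges correspond to the $G$-orbits of pairs $(A,c)$, where $A$ has order two and fixes $c\in\cC$. These in turn correspond to the conjugacy classes of involutions in the groups $P\in\cP$. Likewise, the orbits of vertices of the second kind correspond to the conjugacy classes of involutions in the groups $\bar P$. In each instance the stabilizer is given by the centralizer of the involution in $P$ or $\bar P$. The contributions are as follows.
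\begin{itemize}
\item $C$ gives one orbit of edges and one of vertices, both with stabilizer $\bar C$.
\item $H$ gives nothing, and neither does $E$ when it is cyclic.
\item When $E$ is dihedral it has two classes of involutions, while $\bar E$ has one because $n$ is odd. So $E$ gives two orbits of edges and one of vertices, all with stabilizer $\gen{\bar t}$.
\end{itemize}
In the quotient graph of groups, collapse the edge coming from $C$ and, if $E$ is dihedral, one of the two edges coming from $E$. What remains is a vertex with group $\bar C$, carrying in the dihedral case one loop with group $\gen{\bar t}$. Therefore $C^*=\bar C$ or $C^*=\bar C^+$.

\smallskip
By the two cases and Lemma \ref{crit}, the triple $(\bar G,\bar t,\bar H)$ is admissible, and $C^*=F\rtimes\bar C$ with $F$ free of finite rank. Lemma \ref{close}, with $B=\bar C$ and $B'=\bar H$, provides a further quotient which completes the move.
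\end{proof}

The last move adapts the extension step of Rips, Segev and Tent \cite{RST}, in the language of partial actions used in \cite{TZ}. We need it to keep the point stabilizer virtually free and quasiconvex.

\begin{lemma}\label{trans}
For every $g\in G\setminus(H\cup HtH)$ there is a surjective move to a closed triple $(\bar G,\bar t,\bar H)$ under which $g$ is sent into $\bar H\bar t\bar H$.
\end{lemma}

\begin{proof}
Let $G$ act on the right on $\Omega_0=H\backslash G$. Two-point stabilizers are trivial, and involutions fix no point. Put $\alpha=H$, $\beta=\alpha g$ and $\gamma=\alpha t$. Since $t$ swaps $\alpha$ and $\gamma$, and $g\notin HtH$, no element of $G$ carries $\{\alpha,\beta\}$ to $\{\alpha,\gamma\}$.

Let $D$ be the setwise stabilizer of $\{\alpha,\beta\}$. It is trivial or is generated by an involution swapping the two points. Let $D'$ be $1$ or $\gen t$ accordingly, with isomorphism $\varphi:D\to D'$, and form
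\[ G'=\gen{G,\,h\mid h^{-1}dh=\varphi(d)\text{ for }d\in D}. \]
This group is hyperbolic. Write $T$ for its Bass--Serre tree.

\smallskip
{\em The action.} Define $h$ partially by $\alpha h=\alpha$ and $\beta h=\gamma$. Then $(\omega d)h=(\omega h)\varphi(d)$ for $d\in D$ and $\omega$ in the domain. For each $D$-orbit outside the domain, adjoin a new regular $G$-orbit, and let $h$ map the $D$-orbit equivariantly onto a $D'$-orbit in it. Treat each $D'$-orbit outside the range in the same way, using $h^{-1}$. This is possible because $D$ and $D'$ act freely. After countably many rounds we have a transitive action of $G'$ on a set $\Omega\supseteq\Omega_0$. Let $H'$ be the stabilizer of $\alpha$. It contains $h$ and $ght$, so $g\in H'tH'$.

The quotient $\Gamma=H'\backslash T$ has the $G$-orbits on $\Omega$ as vertices and the $D$-orbits as edges, with $\omega D$ running from $\omega G$ to $\omega hG$. By construction, $\Gamma$ is a tree together with $2/|D|$ loops at the vertex $\Omega_0$. The loops are the $D$-orbits in $\{\alpha,\beta\}$. The group of the vertex $\Omega_0$ is $H$, and all other vertex and edge groups are trivial.

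Hence $H'$ is the free product of $H$ and a free group of rank $2/|D|$. So it has no involutions, and $H'=F'\rtimes H$ with $F'$ free of finite rank. It acts properly and cocompactly on a subtree of $T$, so its orbit map to $T$ is a quasi-isometric embedding. The orbit map of $G'$ is Lipschitz, so $H'$ is undistorted in $G'$, and hence quasiconvex.

\smallskip
{\em Malnormality of $H'$.} Suppose that $x\ne1$ fixes two points of $\Omega$. A nontrivial element of $G$ fixes at most one point. So after conjugation we may assume that
\[ x=h^{e_1}g_1\cdots h^{e_m}g_m\qquad(m\ge1,\ e_i=\pm1,\ g_i\in G) \]
is cyclically reduced. Read the indices modulo $m$. Each fixed point of $x$ traces a closed edge path in $\Gamma$.

Suppose that such a path visits a vertex other than $\Omega_0$. At a vertex farthest from $\Omega_0$, it leaves along the edge by which it arrived. That vertex is a regular $G$-orbit. So the corresponding subword is $hg_ih^{-1}$ with $g_i\in D'$, or $h^{-1}g_ih$ with $g_i\in D$. Both are excluded, and so the path uses only the loops.

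Now follow the two fixed points together. Each letter $h$ must carry this pair from $\{\alpha,\beta\}$ to $\{\alpha,\gamma\}$, and each letter $h^{-1}$ must do the reverse. If $e_i=e_{i+1}$, then $g_i$ carries one of these sets to the other, which is impossible. So the signs alternate, and some $g_i$ lies between $h^{-1}$ and $h$. This $g_i$ stabilizes $\{\alpha,\beta\}$, so $g_i\in D$, a contradiction. Thus $H'$ is malnormal.

\smallskip
{\em Centralizers.} Elements of finite order in $G'$ are conjugate into $G$, so the involutions are conjugate to $t$. An element of odd prime order in $G$ fixes no edge of $T$, so its centralizer in $G'$ lies in $G$. If $D=1$, the same argument gives $C_{G'}(t)=C$.

If $D\ne1$, let $C_{G'}(t)$ act on the fixed subtree of $t$. Each vertex group and each edge group has one class of involutions. So there is one orbit of vertices, with stabilizer $C$, and one orbit of edges, with stabilizer $\gen t$. Hence $C_{G'}(t)=C^+$.

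\smallskip
By Lemma \ref{crit}, the triple $(G',t,H')$ is admissible. Lemma \ref{close}, with $B=C$ and $B'=H$, now gives a move defined on $G$ which sends $g$ into the required double coset. The image of $G$ contains the images of $t$ and $H$, so it is non-elementary. Composing with a move from Lemma \ref{generate} makes the map surjective.
\end{proof}

\subsection{The limit}

The triple $(C_0*H_0*\Lambda,\,t,\,H_0)$ is closed, and the centralizer of $t$ in it is $C_0$. Apply Lemma \ref{generate} with $K=\Lambda$. This gives a closed triple $(G_0,t,H_0)$ in which $G_0$ is a quotient of $\Lambda$ and $C_{G_0}(t)=C_0$. We keep the name $t$ for all images of $t$.

List the elements of $\Lambda$ as $g_1,g_2,\ldots$ and its finitely generated subgroups as $K_1,K_2,\ldots$. We choose surjective moves from $(G_{n-1},t,H_{n-1})$ to $(G_n,t,H_n)$ so that
\begin{enumerate}
\item[(a)] the image of $g_n$ in $G_n$ lies in $H_n\cup H_ntH_n$;
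\item[(b)] the image of $K_n$ in $G_n$ is finite or is all of $G_n$.
\end{enumerate}
Lemma \ref{trans} provides (a). If the image of $K_n$ is then non-elementary, we apply Lemma \ref{generate} to it. If it is infinite and elementary, we apply Lemma \ref{kill} to one of its elements of infinite order. This provides (b). Both conditions persist under later surjective moves.

Let $G$ be the direct limit of the groups $G_n$. It is a quotient of $\Lambda$. The finite groups $C_n=C_{G_n}(t)$ and $H_n$ embed in $G$ and form ascending chains. Call their unions $C$ and $H$. By the definition of a move,
\[ C=P\rtimes C_0\quad\text{and}\quad H=Q\rtimes H_0, \]
where $P$ and $Q$ are locally finite $p$-groups. In particular $H$ has no involutions.

Any finite system of equations that holds in $G$ already holds in some $G_n$. Therefore $C=C_G(t)$, every involution of $G$ is conjugate to $t$, and $C$ and $H$ are malnormal.

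By (b), every finitely generated subgroup of $G$ is finite or equal to $G$. For $1\ne h\in H$, the subgroup $\gen{t,h}$ is infinite by Lemma \ref{count}. So $G=\gen{t,h}$, and $G$ is infinite. Every proper subgroup is locally finite. As $G$ is nonabelian, its cyclic subgroups are proper, so $G$ is periodic.

By (a) we have $G=H\cup HtH$. Since $H$ is proper and malnormal, $G$ acts sharply 2-transitively on $H\backslash G$. Involutions fix no point, so the characteristic is 2. Let $\alpha$ be the point $H$, and let $u$ be an involution. Choose $h\in H$ with $\alpha u=\alpha th$. Both $u$ and $t^h$ swap $\alpha$ with $\alpha u$, so $u=t^h$. Thus $H$ is transitive on the involutions, and $G=HC$.

A nontrivial finite 2-subgroup centralizes an involution. So it is conjugate into some $C_n$, and then into $C_0$ by Sylow's theorem. An arbitrary 2-subgroup is proper, hence locally finite, and by the bound just obtained it is finite.

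Finally, let $K$ be a nontrivial normal subgroup of $G$. Then $K$ is transitive, so $G/K$ is a quotient of $H$. Being finitely generated and locally finite, $G/K$ is finite. Hence $K$ is finitely generated and infinite, so $K=G$. Thus $G$ is simple, and in particular it does not split. All assertions of the Monster Theorem are now established. \qed

\end{document}
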